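\documentclass[12pt]{amsart}
\usepackage{amssymb}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\def\R{{\mathbb R}}
\def\Z{{\mathbb Z}}
\def\D{{\mathbb D}}
\def\P{{\mathcal P}}
\def\N{{\mathcal N}}
\def\eps{\varepsilon}
\def\Re{\operatorname{Re}}

\begin{document}

\title[On Progressions with Prescribed Gaps]{On Three-Term Progressions \\ with Gaps Prescribed by a Norm}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
It is shown that for $1<p<\infty$, $p\ne2$, and every $d\ge2$, each subset of $\R^d$ of positive upper Banach density contains three-term arithmetic progressions whose common difference has any prescribed, sufficiently large, $\ell^p$ norm. This removes the restriction to large dimensions from a theorem of Cook, Magyar and Pramanik. Among smooth norms, the conclusion fails precisely for the Euclidean ones. The proof rests on a rigidity property of a restricted Cauchy-Pexider equation.
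\end{abstract}

\maketitle

\section{Introduction}

Given a norm on $\R^d$, a progression with gap $\lambda>0$ is a triple
\begin{equation}\label{prog}
x-y,\quad x,\quad x+y\qquad\text{with }\|y\|=\lambda .
\end{equation}
We say that the norm has the \emph{gap property} if every measurable set $A\subset\R^d$ of positive upper Banach density contains such a triple for all $\lambda\ge\lambda_0(A)$. The upper Banach density is the upper limit of $|A\cap Q|/|Q|$ over cubes $Q$ whose side tends to infinity.

Roth's theorem supplies arbitrarily large gaps for any norm; the difficulty is to obtain all large gaps. With pairs in place of triples, and the Euclidean norm in dimension $d\ge2$, this was done by Furstenberg-Katznelson-Weiss \cite{FKW}, Falconer-Marstrand \cite{FM} and Bourgain \cite{B86}.

Write $|E|$ for the Lebesgue measure of a set and $|x|$ for the Euclidean length of a vector. Put $e(s)=\exp(2\pi is)$ and $\Delta_hf(x)=f(x+h)\overline{f(x)}$. For plane vectors, $[a,b]=a_1b_2-a_2b_1$.

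The gap property does not always hold. Bourgain \cite{B86} considered the set of $x$ for which $|x|^2$ is within $1/10$ of an integer. By the parallelogram law, every Euclidean gap $\lambda$ in this set has $2\lambda^2$ within $2/5$ of an integer. The set $\Z^d+[0,1/(10d)]^d$ disposes of the $\ell^1$ and $\ell^\infty$ norms, and of the case $d=1$.

Cook-Magyar-Pramanik \cite{CMP} discovered that the remaining $\ell^p$ norms do have the gap property, provided that $d$ exceeds a threshold depending on $p$. Their theorem was extended, again in large dimensions, to corners in \cite{DKR} and to longer progressions in \cite{DK}. See \cite{Kovac} for an account of the method and \cite{KS} for recent work on sets of density close to $1$. The method requires a Gowers norm of the oscillating part of the surface measure to be small, and this happens only when $d$ is large. Whether the gap property holds in small dimensions was left open, and to our knowledge has remained so. The main result here is that it holds for all $d\ge2$, and for a much wider class of norms.

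A smooth plane arc of non-zero curvature has a parametrisation $\gamma$ by affine arclength, meaning that $[\gamma',\gamma'']=1$. Then $\gamma'''=-k\gamma'$, where $k$ is the affine curvature.

\begin{definition}
A norm is \emph{nondegenerate} if the unit circle of some two-dimensional subspace contains a $C^\infty$ arc of non-zero curvature on which $2kk''-3k'^2$ is not identically zero.
\end{definition}

\begin{theorem}\label{thm:main}
Let $d\ge2$. Every nondegenerate norm on $\R^d$ has the gap property.
\end{theorem}

Checking the hypothesis in \S\ref{sec:norms} gives a complete answer for two classes of norms.

\begin{theorem}\label{thm:norms}
Let $d\ge2$. The $\ell^p$ norm on $\R^d$, $1\le p\le\infty$, has the gap property if and only if $p\notin\{1,2,\infty\}$. A norm which is $C^\infty$ away from the origin has the gap property if and only if it does not come from an inner product. In the affirmative cases the norm is nondegenerate.
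\end{theorem}

There is also a quantitative version for bounded sets. Results of this type for $\ell^p$ in large dimensions are in \cite{DK}.

\begin{theorem}\label{thm:cube}
For each nondegenerate norm there is a constant $C$ with the following property. If $A\subset[0,1]^d$ is measurable and $|A|\ge\delta>0$, then the gaps of the progressions in $A$ include an interval of length at least $\exp(-C\log^{12}(2/\delta))$.
\end{theorem}

Behind Bourgain's example lies the Cauchy-Pexider equation
\[
f(a)g(b)=h(a+b)\qquad\text{restricted to }\|a-b\|=2\lambda .
\]
For the Euclidean norm it is solved by quadratic phases, and such a solution is destroyed by an arbitrarily small change in $\lambda$ if its frequency is high. The next theorem says that for a nondegenerate norm nothing of the sort occurs, even at the level of correlations. Theorems~\ref{thm:main} and~\ref{thm:cube} are deduced from it in \S\ref{sec:dense}.

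\begin{theorem}\label{thm:holder}
For each nondegenerate norm there are a probability measure $\sigma$ on the unit sphere and constants $c,C>0$ such that
\[
\Lambda_r(\mathbf f)=\iint f_-(x-ry)f_0(x)f_+(x+ry)\,d\sigma(y)\,dx
\]
satisfies $|\Lambda_r(\mathbf f)-\Lambda_{r'}(\mathbf f)|\le C|r-r'|^c$ whenever $r,r'\in[1,2]$, the functions $f_-,f_0,f_+$ are measurable and bounded by $1$, and $f_0$ is supported in a unit cube.
\end{theorem}

The plan of the proof comes from Charalambides \cite{Char}, who solved the Cauchy-Pexider equation with both variables on a hypersurface. He takes several copies of the equation, regroups them so that some unknowns cancel, and shows that the surviving variables are the image of a submersion. A relation on a thin set thereby becomes a relation on an open set. For curves he goes on to deduce smoothness and then differentiates. We carry out these steps for an equation which holds only approximately, and only on a small proportion of its domain. One further obstacle then appears. If $\partial$ is a derivation of the field $\R$, the map $x\mapsto(\partial x_1,\partial x_2)$ solves our equation (\ref{eq}) below for algebraic curves defined over the rationals. Approximate solutions of this kind are excluded in \S\ref{sec:dual} by a sum-product argument over the dual numbers.

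Several other ideas are borrowed. The passage from an oscillatory form to a sublevel set of local frequencies is modelled on Christ \cite{Christ} and Christ-Durcik-Roos \cite{CDR}. Dual functions are used as in Peluse-Prendiville \cite{PP}. Lemma~\ref{lem:lip} uses the rigidity of bipartite frameworks, as in Bolker-Roth \cite{BR}. In \S\ref{sec:dual} we follow Bourgain's reduction \cite{B10} of projection problems to sumsets, and use sets of ratios in the manner of Guth-Katz-Zahl \cite{GKZ}. Progressions with more than three terms are not treated.

\section{A General Strategy}\label{sec:strategy}

Fix an arc $\gamma:I\to\R^2$ as in the definition, identifying its plane with $\R^2$. After shortening it we may assume that $I$ is compact and that, on a neighbourhood of $I$, the function $2kk''-3k'^2$ has no zeros and the tangent turns through less than a right angle. Then $|[\gamma'(t),\gamma'(t')]|$ is comparable to $|t-t'|$, and the chord map $(t,t')\mapsto\gamma(t)-\gamma(t')$ is injective on each side of the diagonal. Also $[\gamma,\gamma']\ne0$, because the arc lies on the unit circle of a norm. Let $\chi$ be a smooth probability density supported in the interior of $I$, and let $\sigma$ be the image of $\chi(t)\,dt$ under $\gamma$.

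We will argue by contradiction along a sequence on which a parameter $\eps$ tends to $0$. Apart from $\gamma$ and some fixed bump functions, all objects may vary along the sequence. We write $X\lesssim Y$ or $X=O(Y)$ if $|X|\le\eps^{-o(1)}Y$. A subset is \emph{large} if it occupies a proportion $\gtrsim1$ of the ambient set. Except for one explicit diagonal argument, each step loses only a bounded power of the factors $\eps^{-o(1)}$ that enter it. The resulting bounds are therefore uniform over the squares, points or directions to which a step is applied. In a large set of tuples of parameters from $I$ we can always discard a small part so that the parameters are $\gtrsim1$ apart.

The following proposition is the heart of the matter. It is proved in \S\ref{sec:prop}.

\begin{proposition}\label{prop}
Let $B$ be a fixed square. There do not exist measurable maps $u_-,u_0,u_+:\R^2\to\R^2$, a large set $E\subset B\times I$ and a real function $w$ on $E$ such that $1\lesssim|w|\lesssim1$ and, for both signs,
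\begin{equation}\label{eq}
u_\pm(x\pm\gamma(t))=u_0(x)\pm w(x,t)\gamma'(t)+O(\eps)\quad\text{on }E .
\end{equation}
\end{proposition}

The rest of this section derives Theorem~\ref{thm:holder} from it. By Fubini's theorem we may take $d=2$, and we may suppose that all three functions are supported in a ball of bounded radius. Let $b\ge0$ be an even $C_c^\infty$ function on $\R$ with integral $1$, and put $\psi(s)=b(s)-2b(2s)$. It suffices to prove that for some $c>0$ and all large $R$,
\begin{equation}\label{decay}
\Big|\int\Lambda_{r(1+s/R)}(\mathbf f)\psi(s)\,ds\Big|\le CR^{-c},\qquad1\le r\le2 .
\end{equation}
Indeed, $\Lambda_r$ is continuous in $r$. Summing (\ref{decay}) over $R,2R,4R,\ldots$ shows that it differs by at most $CR^{-c}$ from $\int\Lambda_{r(1+s/R)}b(s)\,ds$, a function with Lipschitz constant at most $CR$. Now take $R$ comparable to $|r-r'|^{-1/2}$.

By a dilation we may take $r=1$ in (\ref{decay}). The integral there is then
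\[
\Lambda(\mathbf f)=\iint f_-(x-y)f_0(x)f_+(x+y)K(y)\,dy\,dx ,
\]
where $K(y)\,dy=R\psi(R(r-1))\chi(t)\,dr\,dt$ in the coordinates $y=r\gamma(t)$. Note that $|K|\lesssim R$ and $\int|K|\lesssim1$. If (\ref{decay}) fails for every $c$, there is a sequence with $R\to\infty$ along which $|\Lambda(\mathbf f)|\ge R^{-o(1)}$. Set
\[
M=R^{1/10},\qquad r_1=M/R,\qquad r_2=M^{1/2}/R,\qquad\eps=M^{-1/2},
\]
so that $|\Lambda(\mathbf f)|\gtrsim1$. Partition the plane into squares $q$ of side $M^{-7}$. Call a function $g$ with bounded support a \emph{local plane wave} if on each $q$ it has the form
\[
g(x)=e(\xi_q\cdot x)G_q(x),\qquad|G_q|\lesssim1,\quad|\nabla G_q|\lesssim1/r_1 .
\]

\begin{lemma}\label{lem:waves}
There is a triple of local plane waves, supported in a ball of bounded radius, for which $|\Lambda|\gtrsim1$.
\end{lemma}

\begin{proof}
We first show that if $|\Lambda(\mathbf f)|\gtrsim1$, then each member $f$ of the triple satisfies $|\int f\overline g|\gtrsim1$ for some local plane wave $g$. Call the other members $f_1,f_2$. After a translation in $x$,
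\[
\Lambda=\iint f_2(x)f(x+\alpha y)f_1(x+\beta y)K(y)\,dy\,dx
\]
with distinct $\alpha,\beta\in\{\pm1,\pm2\}$. Write $K=\int K_s\,ds$, where $K_s(y)=K(y)r_1^{-1}b((t(y)-s)/r_1)$. The Cauchy-Schwarz inequality in $(x,s)$ removes $f_2$ and replaces $y$ by two variables $y$, $y+h$. By Plancherel's theorem,
\begin{equation}\label{cs}
1\lesssim\int_{|h|\le Cr_1}\int\big|\widehat{\Delta_{\alpha h}f}(\xi)\,\widehat{\Delta_{\beta h}f_1}(-\xi)\,\widehat{L_h}((\beta-\alpha)\xi)\big|\,d\xi\,dh ,
\end{equation}
where
\[
L_h(y)=K(y)\cdot K(y+h)\,r_1^{-1}(b*b)\big((t(y+h)-t(y))/r_1\big).
\]

We need two bounds for $L_h$. Fix $r$ and put $y=r\gamma(t)$. The $t$-derivatives of $\|y+h\|$ and of $t(y+h)-t$ are $O(|h|)$. Hence the factor multiplying $K(y)$ is $O(R/r_1)$ and has $t$-derivative $O(MR/r_1)$. Since $\gamma$ has non-zero curvature, van der Corput's lemma \cite[Chapter VIII]{Stein} gives
\[
|\widehat{L_h}(\xi)|\lesssim MR\,r_1^{-1}|\xi|^{-1/2}.
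\]
So the frequencies $|\xi|\ge M^6$ contribute $O(MRr_1M^{-3})=O(1/M)$ to (\ref{cs}). Next,
\[
\|y+h\|-\|y\|=\frac{[\gamma'(t),h]}{[\gamma'(t),\gamma(t)]}+O(|h|^2),\qquad|h|^2\lesssim1/R .
\]
Thus $L_h(y)\ne0$ forces $[\gamma'(t),h]=O(1/R)$, which confines $t$ to an interval of length $O(1/(R|h|))$. Therefore $\|L_h\|_1\lesssim1/(r_1|h|)$.

The weight $1/(r_1|h|)$ has integral $O(\eta)$ over $|h|\le\eta r_1$, so values of $h$ much smaller than $r_1$ can be discarded. Writing $\mathbb E_h$ for the average over $|h|\le Cr_1$, with a new $C$, we obtain
\[
\mathbb E_h\int_{|\xi|\le M^6}|\widehat{\Delta_hf}(\xi)|^2\,d\xi\gtrsim1 .
\]
By Poincar\'e's inequality, a unit vector in $L^2$ with frequencies at most $M^6$ is within $O(1/M)$ of a function constant on each $q$. By duality,
\[
\sum_q|q|\,\mathbb E_h\Big|\frac1{|q|}\int_q\Delta_hf\Big|^2\gtrsim1 .
\]
Let $f_q=f\mathbf 1_q$ and $d\nu_q=|q|^{-1}|\widehat{f_q}|^2\,d\xi$, a measure of mass $O(1)$. The average of $\Delta_hf$ over $q$ equals $\int e(h\cdot\xi)\,d\nu_q+O(r_1M^7)$. Majorising $\mathbb E_h$ by a weight whose Fourier transform has compact support gives
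\[
\mathbb E_h\Big|\int e(h\cdot\xi)\,d\nu_q\Big|^2\lesssim\sup_{\xi}\nu_q\big(\{|\xi'-\xi|\le1/r_1\}\big).
\]
Let $\xi_q$ attain at least half of this supremum. Take $\Phi\in C_c^\infty(\R^2)$ with $\Phi\ge0$ and $\Phi=1$ on the unit disc. On $q$, define $g$ to be the inverse Fourier transform of $\widehat{f_q}(\xi)\Phi(r_1(\xi-\xi_q))$. Then $g$ is a local plane wave, and
\[
\int f\overline g=\sum_q|q|\int\Phi(r_1(\xi-\xi_q))\,d\nu_q\gtrsim1 .
\]

To finish, write $\Lambda(\mathbf f)=\int fF$, where the dual function $F$ is built from $f_1,f_2$. It is $O(1)$ and has bounded support, and $\int|F|^2\gtrsim1$. So $|\Lambda|\gtrsim1$ persists when $f$ is replaced by $\overline F$. By what we have shown, $|\int gF|\gtrsim1$ for some local plane wave $g$. In other words, $f$ may be replaced by $g$. Do this for each of the three functions in turn.
\end{proof}

Let $\xi_-,\xi_0,\xi_+$ be the piecewise constant frequencies of these three waves, evaluated at $x-\gamma(t)$, $x$, $x+\gamma(t)$ respectively, and put $\Xi=\xi_+-\xi_-$. In the integral defining $\Lambda$, replace $(x,t)$ by $(x+r_2a,\,t+r_2\tau)$ and average against $b(a_1)b(a_2)b(\tau)$. Outside a set of $(x,t)$ of measure $O(r_2M^7)$, none of the three points leaves its square as $a$, $\tau$ and $s$ vary. The amplitudes $G_q$ and $\chi$ then vary by $O(r_2/r_1)=O(\eps)$ and can be frozen. Moreover,
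\[
(1+s/R)\,\gamma(t+r_2\tau)=\gamma(t)+r_2\tau^*\gamma'(t)+(s^*/R)\gamma(t),
\]
where the map $(\tau,s)\mapsto(\tau^*,s^*)$ is within $O(M/R)$ of the identity in $C^1$. This change of variables alters $b(\tau)\psi(s)$ by $O(M/R)$ in $L^1$. Consequently, for some fixed square $B$,
\[
1\lesssim\iint_{B\times I}\big|\widehat{b\otimes b}\big(r_2(\xi_-+\xi_0+\xi_+)\big)\,\widehat b(r_2\,\Xi\cdot\gamma')\,\widehat\psi(\Xi\cdot\gamma/R)\big|\,dx\,dt .
\]
All three factors are $\gtrsim1$ on a large set $E$. They are Schwartz functions, $\widehat\psi(0)=0$, and $1/r_2=\eps R$. Hence on $E$,
\[
|\xi_-+\xi_0+\xi_+|\lesssim\eps R,\qquad|\Xi\cdot\gamma'|\lesssim\eps R,\qquad R\lesssim|\Xi|\lesssim R .
\]
Let $\perp$ denote rotation by a right angle, and put $u_\pm=\xi_\pm^\perp/R$ and $u_0=-\xi_0^\perp/(2R)$. On $E$ we have $u_++u_-=2u_0+O(\eps)$ and $u_+-u_-=2w\gamma'+O(\eps)$, with $1\lesssim|w|\lesssim1$. This is (\ref{eq}), contradicting Proposition~\ref{prop}. Theorem~\ref{thm:holder} therefore follows from that proposition.
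\qed

\section{The Proof of Proposition~\ref{prop}}\label{sec:prop}

Suppose that (\ref{eq}) holds. To \emph{refine} $E$ is to replace it by a large subset. The points $x$ that occur in $E$ are its \emph{base points}. We can always refine so that every base point occurs with a large set of $t$. After that, restricting to any large set of base points is again a refinement. The same remarks apply to the points $x+\gamma(t)$ and to the points $x-\gamma(t)$.

Scales $\rho$ will be powers of $2$, and a $\rho$-square is a dyadic square of side $\rho$. Partition $I$ into intervals $J$ of length comparable to $\rho$. A \emph{cell} is a product $q\times J$ with $q$ a $\rho$-square. Two points $(x,t),(x',t')\in E$ are \emph{linked} if $x+\gamma(t)=x'+\gamma(t')$. Regrouping their two equations cancels $u_+$ and leaves
\begin{equation}\label{link}
u_0(x')-u_0(x)=w\gamma'(t)-w'\gamma'(t')+O(\eps),
\end{equation}
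where $w=w(x,t)$ and $w'=w(x',t')$. The first lemma says that this relation holds for many unrestricted pairs $(x,x')$.

\begin{lemma}\label{lem:link}
If $E$ is large in a cell, then the linked pairs in that cell, parametrised by $(x,t,t')$, have measure $\gtrsim\rho^4$. The pairs $(x,x')$ which come from linked points in a common cell form a set of measure $\gtrsim\rho^2$.
\end{lemma}

\begin{proof}
On a cell, $x+\gamma(t)$ ranges over a set of area $O(\rho^2)$. The first claim follows from the Cauchy-Schwarz inequality. There are $\gtrsim\rho^{-3}$ cells in which $E$ is large, so the triples have total measure $\gtrsim\rho$. Discarding a small part, we may assume that $|t-t'|\gtrsim\rho$. The chord map is then a submersion with Jacobian $\gtrsim\rho$, and it is at most two-to-one. This gives the second claim.
\end{proof}

Take $\rho=1$ and fix an $x'$ which is paired with a large set of $x$. Subtracting $u_0(x')$ from all three maps and refining, we may assume that $u_0$ and $u_\pm$ are $O(1)$ at all points that occur.

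\begin{lemma}\label{lem:lip}
Let $\rho$ be comparable to $\eps^a$, where $0<a\le1$ is fixed. After a refinement, $u_0$ varies by $O(\rho)$ over the base points in each $\rho$-square. The same holds for $u_+$ at the points $x+\gamma(t)$.
\end{lemma}

\begin{proof}
The two statements are symmetric, since we can use $x+\gamma(t)$ as the base point and $-\gamma$ as the curve. We treat $u_0$. We claim that for any such $\rho$ there is a refinement on whose base points
\begin{equation}\label{homothety}
u_0(x)=b_q+h_qx+O(\rho)\qquad(x\in q),
\end{equation}
with $b_q\in\R^2$ and $h_q\in\R$, and whose base points form a large subset of each $\rho$-square $q$ that they meet.

For linked points in a common cell, $x'-x=(t-t')\gamma'(t)+O(\rho^2)$. By (\ref{link}), $u_0(x')-u_0(x)=(w-w')\gamma'(t)+O(\rho)$. So the bracket of these two vectors is $O(\rho^2)$. By Lemma~\ref{lem:link}, for a large set of squares $q$ this holds on a large subset of $q\times q$. Rescale such a square to the unit square, writing $u$ for $u_0$ in the new variable $z$. By H\"older's inequality there are $a_1,a_2,a_3$ spanning a triangle of area $\gtrsim1$, and a large set of $z$, such that
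\begin{equation}\label{three}
[u(z)-u(a_i),z-a_i]=O(\rho),\qquad i=1,2,3 .
\end{equation}
Let $z\mapsto Lz+b_0$ be the affine map agreeing with $u$ at the $a_i$, and put $\phi(z)=[Lz,z]$. Let $\beta_i(z)$ be the barycentric coordinates of $z$, so that $\sum\beta_i(z)(z-a_i)=0$. Multiplying (\ref{three}) by $\beta_i(z)$ and summing gives
\[
\sum_i\beta_i(z)\phi(a_i)-\phi(z)=O(\rho).
\]
A quadratic polynomial which is $O(\rho)$ on a large set has coefficients $O(\rho)$, by Remez's inequality. So $\phi$ has coefficients $O(\rho)$, which means that $L$ is within $O(\rho)$ of a scalar $h$. Subtracting $hz+b_0$ from $u$ does not affect (\ref{three}) and makes $u(a_i)=O(\rho)$. Then $[u(z),a_i-a_j]=O(\rho)$ for all $i,j$, so $u(z)=O(\rho)$. This proves the claim.

Now suppose that $u_0$ varies by $O(\rho_1^\alpha)$ on $\rho_1$-squares, where $0\le\alpha<1$. Apply (\ref{homothety}) at scale $\rho_1$. A large subset of $q$ has diameter $\gtrsim\rho_1$, so $|h_q|\lesssim\rho_1^{\alpha-1}$. Hence $u_0$ varies by $O(\rho_1)$ on squares of side comparable to $\rho_1^{2-\alpha}$. At this finer scale the exponent $\alpha$ has improved to $1/(2-\alpha)$.

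Start with $\alpha=0$, at a scale chosen so that $n$ steps end at $\rho$. We obtain a refinement with variation $O(\rho^{n/(n+1)})$ on $\rho$-squares. This holds for each fixed $n$, so we may let $n$ tend to infinity sufficiently slowly along the sequence.
\end{proof}

From now on, $\rho$ is comparable to $\eps^{1/2}$. Let $\D=\R\oplus\iota\R$, with $\iota^2=0$, be the ring of dual numbers. Give it the Euclidean norm, write $\Re(a+\iota b)=a$, and extend $[\cdot,\cdot]$ bilinearly to $\D^2$. The following lemma is proved in \S\ref{sec:dual}.

\begin{lemma}\label{lem:dual}
Let $\P\subset\D^2$ be a set of points of norm $O(1)$ whose real parts lie in distinct $\rho$-squares of $[0,1]^2$. Let $T\subset I$ consist of $\gtrsim1/\rho$ points, mutually $\gtrsim\rho$ apart. For $\tau\in T$ let
\[
v_\tau=\gamma'(\tau)+\iota w_\tau\gamma''(\tau),\qquad w_\tau=O(1).
\]
Suppose that for each $\tau\in T$ there are $\gtrsim\rho^{-3}$ pairs $P,P'\in\P$ with $[v_\tau,P-P']=O(\rho)$. Then there is a quadratic form $Q$, with coefficients $O(1)$, such that $w_\tau=Q(\gamma'(\tau))+O(\rho)$ for a large set of $\tau\in T$.
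\end{lemma}

\begin{lemma}\label{lem:quad}
After a refinement, $w(x,t)=Q_x(\gamma'(t))+O(\rho)$ on $E$, where $Q_x$ is a quadratic form with coefficients $O(1)$.
\end{lemma}

\begin{proof}
Apply Lemma~\ref{lem:lip} to $u_0$ at the scales $\rho$ and $\rho^2$, and to $u_+$ at scale $\rho$. In each cell, keep only the points for which $x+\gamma(t)$ lies in the most popular $\rho$-square. By (\ref{eq}), $w$ then varies by $O(\rho)$ on each cell. For a large set of squares $q$, the set $E$ is large in $q\times J$ for $\gtrsim1/\rho$ intervals $J$. Fix such a $q$. Let $T$ be the set of midpoints of these intervals, and let $w_\tau$ be a value of $w$ on the corresponding cell.

Let $x_q$ be the lower left corner of $q$, and let $u_q$ be the value of $u_0$ at some base point in $q$. To each base point $x\in q$ associate
\[
P(x)=\frac{x-x_q}{\rho}+\iota\,\frac{u_0(x)-u_q}{\rho}\in\D^2 .
\]
This is $O(1)$, and it varies by $O(\rho)$ on each $\rho^2$-square. Form $\P$ by taking one value of $P$ from each $\rho^2$-square that contains base points.

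Consider linked points in the cell with midpoint $\tau$. Put $s=(t-t')/\rho$ and $s_1=(w-w')/\rho$, both of which are $O(1)$. By Taylor's formula and (\ref{link}),
\begin{align*}
P(x')-P(x)&=s\gamma'(\tau)+\iota\big(s_1\gamma'(\tau)+sw_\tau\gamma''(\tau)\big)+O(\rho)\\
&=(s+\iota s_1)v_\tau+O(\rho).
\end{align*}
So $[v_\tau,P(x')-P(x)]=O(\rho)$. These linked pairs have measure $\gtrsim\rho^4$. Those with $x$ and $x'$ in two given $\rho^2$-squares have measure $O(\rho^4\cdot\rho\cdot\rho^2)$. Thus there are $\gtrsim\rho^{-3}$ pairs in $\P$, and Lemma~\ref{lem:dual} applies. Let $Q_x$ be the form it provides, for all $x\in q$, and keep the cells on which its conclusion holds.
\end{proof}

Call a smooth function \emph{tame} if it and each of its derivatives are $O(1)$.

\begin{lemma}\label{lem:smooth}
After a refinement, there are tame maps $U_-,U_0,U_+$ on $\R^2$ which agree with $u_-,u_0,u_+$ up to $O(\rho)$ at the points that occur in (\ref{eq}).
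\end{lemma}

\begin{proof}
By the Cauchy-Schwarz inequality, used twice, there is a large set of tuples $(x,t_1,t_1',t_2,t_2')$ such that $(x,t_i)$ is linked to a point $(x_i,t_i')$ for $i=1,2$. We may assume that the four parameters are $\gtrsim1$ apart and that each $t_i-t_i'$ has a fixed sign. The change of variables to $(x,x_1,x_2)$ is then injective, with Jacobian $\gtrsim1$. So we can fix $x_1,x_2$ and retain a large set $X$ of base points $x$.

By the inverse function theorem, after shrinking $X$ we may assume that it lies in a disc of radius $\gtrsim1$, on whose double $t_i$ and $t_i'$ are tame functions of $x$ and remain $\gtrsim1$ apart. By (\ref{link}) and Lemma~\ref{lem:quad}, for $x\in X$ and $i=1,2$,
\[
[\gamma'(t_i),u_0(x)]=\big[\gamma'(t_i),\,u_0(x_i)+Q_{x_i}(\gamma'(t_i'))\gamma'(t_i')\big]+O(\rho).
\]
The bracket on the right is tame in $x$, and the determinant of this linear system for $u_0(x)$ is $\gtrsim1$ in absolute value. Solving it and multiplying by a cutoff yields $U_0$. Restrict $E$ to base points in $X$.

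Next, there are fixed $t_1,t_2$, at distance $\gtrsim1$, and a large set of points $p$ such that $(p-\gamma(t_i),t_i)\in E$ for $i=1,2$. For these $p$,
\[
[\gamma'(t_i),u_+(p)]=[\gamma'(t_i),U_0(p-\gamma(t_i))]+O(\rho),
\]
and solving yields $U_+$. Refine again, and construct $U_-$ in the same way.
\end{proof}

It remains to differentiate. For tame functions on $B\times I$, write $F\doteq G$ if for some fixed $a>0$ we have $F-G=O(\eps^a)$ on $E$ after a refinement.

\begin{lemma}\label{lem:diff}
If $F\doteq0$, then each first partial derivative satisfies $\partial F\doteq0$.
\end{lemma}

\begin{proof}
Let $F=O(\eps^a)$ on $E$, and let $1\le L\lesssim1$ bound $\partial^2F$. Cut each line in the relevant direction into intervals of length $\eps^{a/3}/(2L)$. If $|\partial F|\ge\eps^{a/3}$ at a point of such an interval, then $|\partial F|\ge\eps^{a/3}/2$ throughout it. So $E$ meets that interval in length $O(\eps^{2a/3})$. Altogether, the part of $E$ on which $|\partial F|\ge\eps^{a/3}$ has measure $O(\eps^{a/3})$, and can be removed.
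\end{proof}

The function $W(x,t)=[U_+(x+\gamma(t))-U_0(x),\gamma''(t)]$ is tame and equals $w+O(\rho)$ on $E$. Thus
\[
U_\pm(x\pm\gamma(t))\doteq U_0(x)\pm W\gamma'(t).
\]
The operator $\partial_t\mp\gamma'\cdot\nabla_x$ annihilates the left side. With primes denoting $t$-derivatives and $L(x)$ the derivative of $U_0$ at $x$, we obtain
\[
0\doteq\mp L\gamma'\pm(W\gamma')'-(\gamma'\cdot\nabla_xW)\gamma' .
\]
Subtracting these two relations gives $(W\gamma')'\doteq L\gamma'$. Now $L$ does not depend on $t$, and $\gamma'''=-k\gamma'$. Two more differentiations therefore give $(W\gamma')'''+k(W\gamma')'\doteq0$. Direct computation shows that for any function $W$,
\begin{equation}\label{ode}
(W\gamma')'''+k(W\gamma')'=(W'''-2kW'-k'W)\gamma'+3W''\gamma'' .
\end{equation}
Hence $W''\doteq0$, so $W'''\doteq0$, and so $2kW'+k'W\doteq0$. Differentiating the last relation gives $3k'W'+k''W\doteq0$. Eliminating $W'$ leaves
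\[
(2kk''-3k'^2)\,W\doteq0 .
\]
The first factor is bounded away from zero on $I$. This contradicts $|w|\gtrsim1$, and proves Proposition~\ref{prop}.
\qed

\section{Projections over the Dual Numbers}\label{sec:dual}

In this section we prove Lemma~\ref{lem:dual}. Two standard facts about finite subsets of an abelian group are needed; see \cite[Chapters 2 and 6]{TV}. In both, $K\ge2$.

\begin{itemize}
\item (Balog-Szemer\'edi-Gowers) Suppose that $|A|,|B|\le Kn$, and that some $n^2/K$ pairs in $A\times B$ have at most $Kn$ distinct sums. Then there are $A'\subset A$ and $B'\subset B$, each of size at least $K^{-C}n$, with $|A'+B'|\le K^Cn$.
\item (Pl\"unnecke-Ruzsa) If $|S|\ge n/K$ and $|S+S_i|\le Kn$ for $1\le i\le m$, then $|\pm S_1\pm\cdots\pm S_m|\le K^{C_m}n$.
\end{itemize}

For $S\subset\D$, let $N(S)$ be the number of $\rho$-squares that $S$ meets. Rounding to the grid shows that both facts hold for $N$, up to constant factors. Call $a\in\D$ a \emph{unit} if $|a|\lesssim1$ and $|\Re a|\gtrsim1$. Multiplication by a unit changes $N$ by a factor $O(1)$ in either direction. Write $S\sim S'$ if $N(S+S')\lesssim1/\rho$. By the second fact, if $S_1\sim S\sim S_2$ and $N(S)\gtrsim1/\rho$, then $S_1\sim S_2$.

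\subsection*{From projections to sumsets}
Put $\pi_\tau(P)=[v_\tau,P]$, and call $P'$ a partner of $P$ if $\pi_\tau(P-P')=O(\rho)$ as in the hypothesis. Since $\Re\pi_\tau(P)=[\gamma'(\tau),\Re P]$, only $O(1/\rho)$ points of $\P$ can have $\Re\pi_\tau(P)$ in a given interval of length $O(\rho)$. So each point has $O(1/\rho)$ partners, and the set $\P_\tau$ of points with $\gtrsim1/\rho$ partners has $\gtrsim\rho^{-2}$ elements. Points whose images under $\pi_\tau$ are sufficiently far apart have no common partners. It follows that
\begin{equation}\label{graph}
\pi_\tau(\P_\tau)\text{ meets }O(1)\text{ $\rho$-squares above each real interval of length }\rho .
\end{equation}
In particular, $N(\pi_\tau(\P_\tau))\lesssim1/\rho$.

By H\"older's inequality there are $\tau_1,\tau_2\in T$ such that, after replacing $T$ by a large subset, $\P_{\tau_1}\cap\P_{\tau_2}\cap\P_\tau$ has $\gtrsim\rho^{-2}$ elements for all $\tau\in T$. We may arrange that $\tau_1,\tau_2,\tau$ are $\gtrsim1$ apart. Write $v_i$ and $\pi_i$ for $v_{\tau_i}$ and $\pi_{\tau_i}$. Let $A$ and $B$ be the sets $\pi_1(\P_{\tau_1})$ and $\pi_2(\P_{\tau_2})$, rounded to the grid. We have the identity
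\[
[v_1,v_2]\,\pi_\tau=[v_\tau,v_2]\,(\pi_1+\mu_\tau\pi_2),\qquad\mu_\tau=\frac{[v_1,v_\tau]}{[v_\tau,v_2]},
\]
in which all the brackets are units. The map $(\pi_1,\pi_2)$ has an inverse of norm $O(1)$. So there are $\gtrsim\rho^{-2}$ pairs $(a,b)\in A\times B$ for which the sums $a+\mu_\tau b$ meet only $O(1/\rho)$ squares. The Balog-Szemer\'edi-Gowers theorem provides $A_\tau\subset A$ and $B_\tau\subset B$, each of size $\gtrsim1/\rho$, with $A_\tau\sim\mu_\tau B_\tau$.

Apply the Cauchy-Schwarz inequality to the subsets $A_\tau\times B_\tau$ of $A\times B$. It gives $\tau_3\in T$ such that, after $T$ is shrunk again, both $A'=A_\tau\cap A_{\tau_3}$ and $B'=B_\tau\cap B_{\tau_3}$ have size $\gtrsim1/\rho$ for all $\tau\in T$. Put
\[
G=A_{\tau_3},\qquad a_\tau=\mu_\tau/\mu_{\tau_3}.
\]
From $G\sim\mu_{\tau_3}B_{\tau_3}$ we get $G\sim G$, and also $a_\tau G\sim\mu_\tau B'$. Therefore
\[
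G\sim A'\sim\mu_\tau B'\sim a_\tau G,\qquad\text{and so}\qquad G\sim a_\tau G .
\]

\subsection*{Reduction to Cauchy's equation}
Call $a\in\D$ \emph{good} if $|a|\lesssim1$ and $G\sim aG$. Thus $1$ and all the $a_\tau$ are good. By the Pl\"unnecke-Ruzsa inequality, sums and differences of boundedly many good elements are good. If $a$ and $b$ are good then $aG\sim bG$, so $a/b$ is good whenever $b$ is a unit. A good element also remains good when $O(\rho)$ is added to it. We claim that
\begin{equation}\label{nil}
\text{if }s\in\R\text{ and }\iota s\text{ is good, then }s=O(\rho).
\end{equation}
Indeed, by (\ref{graph}) the set $\Re G$ meets $\gtrsim1/\rho$ intervals of length $\rho$. Hence $s\Re G$ meets $\gtrsim|s|/\rho$ such intervals. Since $G+\iota sG=G+\iota s\Re G$, we get $|s|/\rho^2\lesssim N(G+\iota sG)\lesssim1/\rho$.

The real parts of the $a_\tau$ are $F(\tau)$, where
\[
F(t)=\frac{[\gamma'(\tau_1),\gamma'(t)]\,[\gamma'(\tau_3),\gamma'(\tau_2)]}{[\gamma'(t),\gamma'(\tau_2)]\,[\gamma'(\tau_1),\gamma'(\tau_3)]}.
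\]
This is a fractional linear function of the slope of $\gamma'(t)$. For $\tau,\tau'\in T$ it satisfies $|F(\tau)-F(\tau')|\gtrsim|\tau-\tau'|$ and $|F'(\tau)|\gtrsim1$.

Let $\xi\in[0,1]$ be arbitrary. The $\gtrsim\rho^{-2}$ numbers $F(\tau)+\xi F(\tau')$ are all $O(1)$, so $\gtrsim1/\rho$ of them lie in a single interval of length $\rho$. Each $\tau'$ occurs $O(1)$ times among these. Hence there are two such pairs, $(\tau,\tau')$ and $(\theta,\theta')$, for which $a_{\theta'}-a_{\tau'}$ is a unit. The quotient $(a_\tau-a_\theta)/(a_{\theta'}-a_{\tau'})$ is good and has real part $\xi+O(\rho)$. After adjusting it by $O(\rho)$ we obtain, for \emph{every} $\xi\in[0,1]$, a good element
\[
\xi+\iota D(\xi),\qquad D(\xi)=O(1),
\]
with bounds uniform in $\xi$.

By (\ref{nil}), the function $D$ satisfies Cauchy's equation up to $O(\rho)$ on the whole interval. We need only one instance of this. Let $\xi^*$ be whichever of $2\xi$ and $2\xi-1$ lies in $[0,1]$. Then $\iota(2D(\xi)-D(\xi^*))$ is good, so $2D(\xi)=D(\xi^*)+O(\rho)$. Taking suprema gives $\sup|D|\lesssim\rho$.

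For each $\tau\in T$, one of the good units $\pm a_\tau^{\pm1}$ has real part $\xi\in[0,1]$. Subtract $\xi+\iota D(\xi)$ from it and apply (\ref{nil}). We conclude that
\begin{equation}\label{real}
a_\tau=F(\tau)+O(\rho).
\end{equation}

\subsection*{Conclusion}
Let $Q$ be the quadratic form with $Q(\gamma'(\tau_i))=w_{\tau_i}$ for $i=1,2,3$. Its coefficients are $O(1)$. Write $Q(z)=[z,Lz]$ for a real matrix $L$. Then $L\gamma'=\alpha\gamma'+Q(\gamma')\gamma''$ for some real function $\alpha$, and so
\[
(1-\iota L)v_\tau=(1-\iota\alpha(\tau))\Big(\gamma'(\tau)+\iota\big(w_\tau-Q(\gamma'(\tau))\big)\gamma''(\tau)\Big).
\]
The number $a_\tau$ is a cross-ratio of $v_1,v_2,v_{\tau_3},v_\tau$. It is unchanged when an invertible matrix is applied to all four vectors, or when one of them is multiplied by an invertible scalar. The first three vectors can thus be made real, and we find that
\[
a_\tau=F(\tau)+\iota\big(w_\tau-Q(\gamma'(\tau))\big)F'(\tau).
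\]
Together with (\ref{real}), this proves Lemma~\ref{lem:dual}. The proof of Theorem~\ref{thm:holder} is now complete.
\qed

\section{Progressions in Dense Sets}\label{sec:dense}

For a measurable set $A\subset\R^d$ and a cube $Q$, define
\[
\N_Q(\lambda)=\frac1{|Q|}\int_Q\int\mathbf 1_A(x-\lambda y)\mathbf 1_A(x)\mathbf 1_A(x+\lambda y)\,d\sigma(y)\,dx .
\]
If this is positive, then $A$ contains a progression (\ref{prog}). Suppose that $\lambda$ is at most the side of $Q$. Dilate by $1/\lambda$, cover the dilated cube by unit cubes, and apply Theorem~\ref{thm:holder} in each. This gives
\begin{equation}\label{slow}
|\N_Q(\lambda')-\N_Q(\lambda)|\le C(\lambda'/\lambda-1)^c\qquad(\lambda\le\lambda'\le2\lambda).
\end{equation}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Choose cubes $Q_j$, with sides tending to infinity, such that $|A\cap Q_j|/|Q_j|\to\delta>0$. Let $\mu_j$ be the law of the sequence $(\mathbf 1_A(x+my))_{m\in\Z}$, where $x$ is uniform on $Q_j$ and $y$ has law $\sigma$. Along a subsequence, the $\mu_j$ converge weakly to a probability measure $\mu$ on $\{0,1\}^{\Z}$ which is invariant under the shift $S$. Let $Y$ be the set of sequences whose zeroth entry is $1$. Then $\mu(Y)=\delta$, and for positive integers $m$,
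\[
\N(m):=\lim_j\N_{Q_j}(m)=\mu(S^mY\cap Y\cap S^{-m}Y).
\]
Furstenberg \cite{Furst} proved that for any measure-preserving system and any set $Y$ of positive measure, the Ces\`aro means of the right side converge to a positive limit. Call this limit $\ell$.

For each fixed $\eta\in(0,1)$, the average of $\N$ over the integers in $[m,(1+\eta)m]$ also tends to $\ell$. By (\ref{slow}), that average is within $C\eta^c$ of $\N(m)$. Hence $\N(m)\to\ell$. Using (\ref{slow}) once more,
\[
\liminf_j\N_{Q_j}(\lambda)\ge\N(\lfloor\lambda\rfloor)-C\lambda^{-c}>0
\]
for all sufficiently large real $\lambda$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:cube}]
By the theorem of Kelley-Meka \cite{KM}, there is an integer $n\le\exp(C\log^{12}(2/\delta))$ such that every subset of $\{1,\ldots,n\}$ of density at least $\delta/2^{d+1}$ contains a non-trivial three-term progression. Let $Q=[0,1]^d$. Put $\lambda_1=1/(C_0n)$, where $C_0\ge1$ is such that $|y|\le C_0/2$ on the unit sphere.

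For fixed $y$, the number of $m\in\{1,\ldots,n\}$ with $x+m\lambda_1y\in A$ has integral $n|A|$ over $x\in[-1/2,3/2]^d$. So it is at least $\delta n/2^{d+1}$ on a set of $x$ of measure at least $\delta/2$. For each such $x$, these values of $m$ include a progression. Summing over its possible centres and differences, and integrating in $x$ and $y$, gives
\[
n\sum_{m=1}^n\N_Q(m\lambda_1)\ge\delta/2 .
\]
Thus $\N_Q(\lambda)\ge\delta/(2n^2)$ for some $\lambda\in[\lambda_1,1]$. By (\ref{slow}), $\N_Q$ is positive on an interval of length $\lambda_1(\delta/(Cn^2))^{1/c}$, as required.
\end{proof}

\section{Smooth Norms and $\ell^p$ Norms}\label{sec:norms}

In this section we prove Theorem~\ref{thm:norms}. The negative assertions follow from the examples in the introduction, since all inner product norms are linearly equivalent. By Theorem~\ref{thm:main}, it remains to show that the other norms in the statement are nondegenerate.

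\begin{lemma}\label{lem:orbit}
If $2kk''=3k'^2$ on a connected smooth arc of non-zero curvature, then the arc lies in an orbit of an affine vector field.
\end{lemma}

\begin{proof}
Where $k\ne0$, the equation says that $|k|^{-1/2}$ is an affine function of $t$. In particular, $k$ cannot tend to zero at a finite value of $t$. So $k$ vanishes either everywhere or nowhere. Put $W=1$ in the first case and $W=|k|^{-1/2}$ in the second. Then $W$ has no zeros, $W''=0$ and $2kW'+k'W=0$.

By (\ref{ode}), the vector $X=W\gamma'$ satisfies $X'''+kX'=0$. Define a matrix $L(t)$ by $L\gamma'=X'$ and $L\gamma''=X''$. Differentiation gives $L'\gamma'=0$ and $L'\gamma''=X'''+kX'=0$. So $L$ is constant, and $W\gamma'=L\gamma+b_0$ for a constant vector $b_0$. The vector field $z\mapsto Lz+b_0$ is therefore tangent to the arc and has no zeros on it.
\end{proof}

For the $\ell^p$ norm with $1<p<\infty$ and $p\ne2$, let $\Gamma$ be the part of the unit circle of a coordinate plane that lies in the open first quadrant. Its curvature is non-zero, and tends to $0$ or $\infty$ at both ends.

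For a smooth norm which does not come from an inner product, the parallelogram law fails for some pair of vectors, by the theorem of Jordan and von Neumann \cite{JvN}. The unit circle of their span is a smooth closed curve which is not an ellipse. Let $\Gamma$ be a component of the set on which its curvature is non-zero. Either $\Gamma$ is the whole curve, or its curvature tends to $0$ at both ends.

In each case, suppose that $2kk''=3k'^2$ throughout $\Gamma$. By Lemma~\ref{lem:orbit}, $\Gamma$ lies in an orbit of an affine flow. The flow acts transitively on this orbit by affine maps, so the curvature of the orbit is everywhere finite and non-zero. Hence $\Gamma$ cannot have an end inside the orbit, and must be all of it. But a bounded orbit of an affine flow in the plane has the form $z_0+z_1\cos\omega s+z_2\sin\omega s$. So $\Gamma$ is a complete ellipse, contrary to its construction. The norm is therefore nondegenerate.
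\qed

\begin{thebibliography}{99}

\bibitem{BR}
E.~D.~Bolker and B.~Roth,
{\em When is a bipartite graph a rigid framework?},
Pacific J. Math. 90 (1980), 27--44.

\bibitem{B86}
J.~Bourgain,
{\em A Szemer\'edi type theorem for sets of positive density in $\R^k$},
Israel J. Math. 54 (1986), 307--316.

\bibitem{B10}
J.~Bourgain,
{\em The discretized sum-product and projection theorems},
J. Anal. Math. 112 (2010), 193--236.

\bibitem{Char}
M.~Charalambides,
{\em On restricting Cauchy-Pexider equations to submanifolds},
arXiv preprint (2012).

\bibitem{Christ}
M.~Christ,
{\em On certain trilinear oscillatory integral inequalities},
Adv. Nonlinear Stud. 25 (2025), 502--553.

\bibitem{CDR}
M.~Christ, P.~Durcik and J.~Roos,
{\em Trilinear smoothing inequalities and a variant of the triangular Hilbert transform},
Adv. Math. 390 (2021), 107863.

\bibitem{CMP}
B.~Cook, \'A.~Magyar and M.~Pramanik,
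{\em A Roth-type theorem for dense subsets of $\R^d$},
Bull. Lond. Math. Soc. 49 (2017), 676--689.

\bibitem{DK}
P.~Durcik and V.~Kova\v{c},
{\em A Szemer\'edi-type theorem for subsets of the unit cube},
Anal. PDE 15 (2022), 507--549.

\bibitem{DKR}
P.~Durcik, V.~Kova\v{c} and L.~Rimani\'c,
{\em On side lengths of corners in positive density subsets of the Euclidean space},
Int. Math. Res. Not. (2018), 6844--6869.

\bibitem{FM}
K.~J.~Falconer and J.~M.~Marstrand,
{\em Plane sets with positive density at infinity contain all large distances},
Bull. London Math. Soc. 18 (1986), 471--474.

\bibitem{Furst}
H.~Furstenberg,
{\em Ergodic behavior of diagonal measures and a theorem of Szemer\'edi on arithmetic progressions},
J. Analyse Math. 31 (1977), 204--256.

\bibitem{FKW}
H.~Furstenberg, Y.~Katznelson and B.~Weiss,
{\em Ergodic theory and configurations in sets of positive density},
in Mathematics of Ramsey Theory, Springer (1990), 184--198.

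\bibitem{GKZ}
L.~Guth, N.~H.~Katz and J.~Zahl,
{\em On the discretized sum-product problem},
Int. Math. Res. Not. (2021), 9769--9785.

\bibitem{JvN}
P.~Jordan and J.~von Neumann,
{\em On inner products in linear, metric spaces},
Ann. of Math. 36 (1935), 719--723.

\bibitem{KM}
Z.~Kelley and R.~Meka,
{\em Strong bounds for 3-progressions},
Proc. 64th IEEE Symposium on Foundations of Computer Science (2023), 933--973.

\bibitem{Kovac}
V.~Kova\v{c},
{\em Density theorems for anisotropic point configurations},
arXiv:2008.01060.

\bibitem{KS}
V.~Kova\v{c} and A.~A.~Santos Sep\v{c}i\'c,
{\em Near-optimal density theorems for large dilates of large point configurations},
arXiv:2604.18544.

\bibitem{PP}
S.~Peluse and S.~Prendiville,
{\em Quantitative bounds in the nonlinear Roth theorem},
Invent. Math. 238 (2024), 865--903.

\bibitem{Stein}
E.~M.~Stein,
{\em Harmonic Analysis: Real-Variable Methods, Orthogonality, and Oscillatory Integrals},
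Princeton University Press (1993).

\bibitem{TV}
T.~Tao and V.~Vu,
{\em Additive Combinatorics},
Cambridge University Press (2006).

\end{thebibliography}
\end{document}
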